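\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PGaL}{\operatorname{P\Gamma L}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Locally compact sharply $2$- and $3$-transitive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-discrete, $\sigma$-compact, totally disconnected locally compact group which acts continuously and sharply $2$-transitively, in characteristic different from $2$, splits.

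If the action is sharply $3$-transitive instead, the group is a finite extension of $\PSL_2(k)$ acting on the projective line over a non-archimedean local field $k$. Outside characteristic $2$, this completes the classification of the sharply multiply transitive actions on compact spaces begun by Tits.
\end{abstract}

\maketitle

\section{Introduction}
A permutation group is {\em sharply $n$-transitive} if it acts regularly on the $n$-tuples of distinct points. The basic examples for $n=2$ and $n=3$ are the affine and the projective group of a line over a field. A sharply $2$-transitive group {\em splits} if it has a regular normal subgroup, or equivalently, if the near-domain which coordinatizes it is a near-field. Its {\em characteristic} is $2$ if its involutions are fixed-point-free. Otherwise all products of two distinct involutions are conjugate, and the characteristic is their order (an odd prime), or $0$ if that order is infinite. The characteristic of a sharply $3$-transitive group is that of a point stabilizer.

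Splitting holds for finite groups, but fails in general. There are counterexamples in characteristic $2$ \cite{RST}, in characteristic $0$ \cite{RT}, and in all large prime characteristics \cite{AAT}. There are also sharply $3$-transitive groups with non-split point stabilizers \cite{Te}, even inside $\operatorname{SL}_4(\Z)$ \cite{AA}. On the positive side, sharply $2$-transitive groups split in characteristic $3$ \cite{KW}, as do the point stabilizers of sharply $3$-transitive groups in characteristic $p\equiv1\bmod 3$ \cite{Ker}. Alt\i nel, Berkman and Wagner \cite{ABW} proved splitting in characteristic $2$ for groups of finite Morley rank, and in characteristic $0$ for virtually abelian point stabilizers.

One of the oldest hypotheses under which these groups have been studied is local compactness. Tits \cite{Ti1,Ti2} determined the sharply $2$- and $3$-transitive continuous actions on connected locally compact spaces. All of them come from the real numbers, the complex numbers or the quaternions. He also showed that there is no infinite sharply $n$-transitive group for $n\ge4$. Carette and Dreesen \cite{CD} took up the remaining case for compact spaces, where the space is infinite and disconnected. They excluded $n=2$, and showed that for $n=3$ one has a locally compact hyperbolic group acting on its boundary; the groups themselves were not determined. To the best of our knowledge, both parts of the following have remained open.

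\begin{problem}\label{problem}
Let $G$ be a $\sigma$-compact locally compact group acting continuously on a locally compact space $X$ which is neither discrete nor connected.
\begin{enumerate}
\item[(i)] If $G$ is sharply $2$-transitive, does it split?
\item[(ii)] If $G$ is sharply $3$-transitive, is $X$ the projective line over a local field $k$, with $\PSL_2(k)\le G\le\PGaL_2(k)$?
\end{enumerate}
\end{problem}

We shall answer both questions affirmatively in every characteristic different from $2$ (Theorems \ref{split} and \ref{three}), and list the groups occurring in (ii) (Corollary \ref{list}). The closest earlier results start from the existence of the regular normal subgroup. Grundh\"ofer \cite{Gr} studied near-fields over $p$-adic fields, Caprace, De Medts and Gr\"uninger \cite{CDM,CG} classified Moufang sets with torsion-free or abelian root groups at the boundary of a tree, and Gr\"uninger \cite{Gru} treated split sharply $3$-transitive groups whose near-field has finite dimension over its kernel. Our main contribution is thus the splitting theorem.

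Its proof loosely resembles the pigeonhole argument of \cite[Proposition 2.5]{ABW}, which in turn adapts one by Kerby \cite{Ker}. There, two of the coefficients measuring non-associativity must agree modulo a subgroup of finite index, and rescaling by the point stabilizer turns this coincidence into commutation. We have no such subgroup, but a compact open subgroup provides a whole tower of quotients. In each of them many involutions must coincide, and rescaling by a contracting element shows that they coincide too often for the translations not to commute. As in \cite[Section 5]{ABW}, a field is then obtained from a large abelian subgroup of the stabilizer.

We do not settle characteristic $2$. Our count identifies the involutions with their fixed points, which is impossible there, and both parts of Problem \ref{problem} remain open in that case.

For sharply multiply transitive groups we refer to \cite{Ker}, for locally compact groups to \cite{HR,Fo}, and for pro-$p$ groups to \cite{DDMS}. All spaces are Hausdorff, and groups act on the left.

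\section{Involutions and translations}\label{sec2}
Note that in Problem \ref{problem} the group $G$ is totally disconnected. Indeed, its identity component is normal, hence trivial or transitive, and in the latter case $X$ would be connected.

Until the end of Section \ref{sec4}, $G$ will be a $\sigma$-compact totally disconnected locally compact group, acting continuously and sharply $2$-transitively on a non-discrete locally compact space $X$, in characteristic $\ne2$. We fix a point $0\in X$, and let $H$ be its stabilizer.

\begin{fact}[{\cite{Ker}, \cite[Section 11.4]{BN}}]\label{basic}\
\begin{enumerate}
\item Every $a\in X$ is fixed by exactly one involution $i_a$. Hence $gi_ag^{-1}=i_{ga}$ for $g\in G$, and $i=i_0$ is central in $H$.
\item The products of two distinct involutions are conjugate and fixed-point-free.
\item Put $T=\{i_ai:a\in X\}$. Then $\tau\mapsto\tau(0)$ is a bijection from $T$ to $X$, and $H$ acts transitively on $T\setminus\{1\}$ by conjugation.
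\item $G$ splits if and only if $T$ is a subgroup. In that case $T$ is abelian, regular and normal.
\end{enumerate}
\end{fact}

We call the elements of $T$ {\em translations}.

\begin{fact}\label{open}
If a $\sigma$-compact locally compact group acts continuously and transitively on a locally compact space, then the orbit maps are open.
\end{fact}

Thus $X$ is homeomorphic to $G/H$, the map $a\mapsto i_a$ is continuous, and for $z\ne0$ the map $h\mapsto hz$ is a homeomorphism from $H$ to $X\setminus\{0\}$. In particular $H$ acts properly on $X\setminus\{0\}$, and an open subgroup of $H$ has open orbits there. Being homogeneous, $X$ has no isolated points.

By van Dantzig's Theorem, $G$ has arbitrarily small compact open subgroups. Intersecting one of them with its conjugate under $i$ and adjoining $i$, we obtain compact open subgroups $L$ containing $i$ such that the compact open set $L0$ is arbitrarily small. For such an $L$ we write
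\[B=L0,\qquad V=L\cap H,\qquad P=\overline{\langle i_ai_b:a,b\in B\rangle}.\]
The involutions $i_a$ with $a\in B$ form the conjugacy class of $i$ in $L$. So $P$ is a non-trivial closed normal subgroup of $L$.

\begin{lemma}\label{prime}
There is a prime $p$ such that every product of two involutions topologically generates a pro-$p$ group.
\end{lemma}
\begin{proof}
In positive characteristic, let $p$ be the characteristic. In characteristic $0$, choose $a\in B\setminus\{0\}$, and let $C\le L$ be the closure of $\langle i_ai\rangle$. This is an abelian profinite group inverted by $i$. Moreover $i\notin C$, since $i$ does not commute with $i_ai$. So $ci$ is an involution for every $c\in C$, and $C\subseteq T$. Choose $p$ such that the Sylow $p$-subgroup of $C$ contains an element $c\ne1$. Every product of two distinct involutions is conjugate to $c$.
\end{proof}

The following is a well-known consequence of two theorems on finite groups. We include the deduction.

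\begin{fact}\label{finite}
Let $\Gamma$ be a finite group, $p$ a prime, and $j\in\Gamma$ with $j^2=1$. If all products $gjg^{-1}j$ with $g\in\Gamma$ are $p$-elements, then they generate a $p$-group.
\end{fact}
\begin{proof}
Let $O$ be the group they generate; we may assume $j\ne1$. If $p=2$, then $j$ lies in a normal $2$-subgroup by the Baer--Suzuki Theorem, and we are done. If $p$ is odd, then $j$ is central modulo a normal subgroup of odd order by Glauberman's $Z^*$-Theorem \cite{Gl}. So $O$ has odd order, and $O$ is transitive on the conjugates of $j$.

For every prime $\ell$, the involution $j$ normalizes some Sylow $\ell$-subgroup $S_\ell$ of $O$. If $\ell\ne p$ and $g\in S_\ell$, then $gjg^{-1}j$ is a $p$-element of $S_\ell$, hence trivial. So $C_O(j)$ has $p$-power index in $O$, and $O=S_pC_O(j)$. Hence every generator of $O$ has the form $gjg^{-1}j$ with $g\in S_p$, and $O=S_p$.
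\end{proof}

\begin{corollary}\label{prop}
$P$ is a pro-$p$ group.
\end{corollary}
\begin{proof}
By Lemma \ref{prime}, Fact \ref{finite} applies to the image of $i$ in every finite continuous quotient of $L$.
\end{proof}

The next lemma supplies the pigeonholes.

\begin{lemma}\label{orbits}
Let $K$ be a non-trivial closed normal subgroup of $L$. Then $K$ has finitely many orbits on $B$, and they are open. If $a$ and $b$ lie in the same orbit, then $i_ai_b\in K$.
\end{lemma}
\begin{proof}
The group $L$ permutes the $K$-orbits on $B$ transitively. As $B$ is infinite, $K$ cannot fix it pointwise, so $K0$ contains a point $z\ne0$. Since $K0$ is $V$-invariant, it contains the open set $Vz$. Hence all orbits are open, and there are finitely many by compactness. If $b=ka$ with $k\in K$, then $i_ai_b=(i_aki_a)k^{-1}\in K$.
\end{proof}

\section{Existence of a contraction}
In this section we shall find an element of $H$ which contracts a neighbourhood of $0$. It will provide the rescaling in Section \ref{sec4}.

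\begin{lemma}\label{noncompact}
Some cyclic subgroup of $H$ is not relatively compact.
\end{lemma}
\begin{proof}
Suppose not. Then the modular functions of $G$ and of $H$ are both trivial on $H$. So $X\cong G/H$ carries a non-zero $G$-invariant Radon measure $\nu$, necessarily of full support. If we identify $X\setminus\{0\}$ with $H$, then $\nu$ becomes a left Haar measure on $H$, which is also right invariant. The $V$-orbits on $X\setminus\{0\}$ become the cosets $Vh$, so they all have the same positive measure. Now $B\setminus\{0\}$ is a union of such orbits. It is not compact, as $0$ is not isolated, so there are infinitely many of them. This contradicts $\nu(B)<\infty$.
\end{proof}

\begin{proposition}\label{contraction}
There are $s\in H$ and a neighbourhood of $0$ on which $s^n$ converges uniformly to $0$ as $n\to+\infty$.
\end{proposition}
\begin{proof}
Let $s$ generate a subgroup of $H$ which is not relatively compact. By Weil's Lemma $\langle s\rangle$ is infinite and discrete. So by properness:
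\begin{equation}\label{proper}
\text{if $C,C'\subseteq X\setminus\{0\}$ are compact, then $s^nC\cap C'=\emptyset$ for $|n|$ large.}
\end{equation}
Fix a compact open neighbourhood $Y$ of $0$. It follows from (\ref{proper}) that if $C\subseteq X\setminus\{0\}$ is compact and $s^nC\subseteq Y$ for all large $n$, then $s^n\to0$ uniformly on $C$.

We claim that, after possibly replacing $s$ by $s^{-1}$, there is $z\ne0$ with $s^nz\to0$. If the forward orbit of some $z\ne0$ stays in $Y$, this is clear. Otherwise consider the decreasing compact sets
\[E_n=\{y\in Y: sy\notin Y,\text{ and }s^{-j}y\in Y\text{ for }0\le j\le n\}.\]
Choose $x\ne0$ so close to $0$ that $x,sx,\ldots,s^nx\in Y$. The last point of its forward orbit before the first exit from $Y$ lies in $E_n$. So no $E_n$ is empty, and there is $z\in\bigcap_nE_n$. Then $z\ne0$ and $s^{-n}z\in Y$ for all $n\ge0$. This proves the claim.

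Put $y=i_z(0)$. Then $y\ne0$, and $s^ny=i_{s^nz}(0)\to i(0)=0$. Let $C$ be a compact neighbourhood of $y$ in $X\setminus\{0\}$. The set $Y\setminus s^{-1}Y$ is compact and does not contain $0$. So there is $n_0$ with $s^{n_0}y\in Y$ such that $s^nC$ is disjoint from $Y\setminus s^{-1}Y$ for all $n\ge n_0$. Then $C_0=C\cap s^{-n_0}Y$ is a compact neighbourhood of $y$, and by induction $s^nC_0\subseteq Y$ for all $n\ge n_0$. Hence $s^n\to0$ uniformly on $C_0$.

Finally, $i_zC_0$ is a neighbourhood of $i_z(y)=0$, and
\[s^n(i_zC_0)=i_{s^nz}(s^nC_0).\]
Since $i_{s^nz}\to i$ and the action is continuous, $s^n\to0$ uniformly on $i_zC_0$.
\end{proof}

\section{Commutativity of the translations}\label{sec4}
From now on we choose $L$ such that $B$ is contained in the neighbourhood given by Proposition \ref{contraction}. We write $P^{(0)}=P$, and $P^{(n+1)}$ for the closure of the derived group of $P^{(n)}$. All these groups are normal in $L$.

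\begin{proposition}\label{abelian}
$P$ is abelian.
\end{proposition}
\begin{proof}
Suppose $P^{(1)}\ne\{1\}$. By Lemma \ref{orbits} the orbit $P^{(1)}0$ is open. Replacing $s$ by a power, we may assume $sB\subseteq P^{(1)}0$. The group $sPs^{-1}$ is topologically generated by the products $i_ai_b$ with $a,b\in sB$, and these lie in $P^{(1)}$ by the same lemma. Therefore
\begin{equation}\label{shift}
sP^{(n)}s^{-1}\le P^{(n+1)}\quad\text{for all }n\ge0.
\end{equation}
In particular no $P^{(n)}$ is trivial.

Let $N_n$ be the number of orbits of $P^{(n)}$ on $B$, which is finite. As $sB$ is open in the compact set $B$, some finite number $m$ of its $L$-translates cover $B$. Now $sB$ is the union of $N_n$ orbits of $sP^{(n)}s^{-1}$, so by (\ref{shift}) it meets at most $N_n$ orbits of $P^{(n+1)}$. The same holds for its $L$-translates, since $L$ normalizes $P^{(n+1)}$. Thus $N_{n+1}\le mN_n$, and $N_n\le m^nN_0$. By Lemma \ref{orbits} we obtain:
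\begin{equation}\label{count}
\text{the involutions $i_a$ with $a\in B$ have at most $m^nN_0$ images in $L/P^{(n)}$.}
\end{equation}

Let $F\ni0$ be a set of representatives for the orbits of $P^{(1)}$ on $B$. The finitely many elements $i_ai$ with $a\in F$ topologically generate $P$ modulo $P^{(1)}$. Since $P$ is a pro-$p$ group, $P^{(1)}$ is contained in its Frattini subgroup, and they topologically generate $P$.

Put $\bar P=P/P^{(n)}$. By (\ref{count}), the image of each $i_a$ with $a\in F$ has at most $m^nN_0$ conjugates under $\bar P$. An element of $\bar P$ which commutes with all these images is central, so
\[|\bar P:Z(\bar P)|\le(m^nN_0)^{|F|}\le p^{cn}\]
for all $n\ge1$, where the integer $c$ does not depend on $n$. Hence $\bar P$ is nilpotent of class at most $cn+1$.

Choose $n$ with $2^{n-1}>cn+1$. The $(n-1)$-st derived group of $\bar P$ is contained in the $2^{n-1}$-th term of its lower central series, and so is trivial. This means that $P^{(n-1)}=P^{(n)}$. But a non-trivial pro-$p$ group has a continuous quotient of order $p$, so $P^{(n-1)}=\{1\}$, a contradiction.
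\end{proof}

\begin{theorem}\label{split}
Let $G$ be a $\sigma$-compact totally disconnected locally compact group acting continuously and sharply $2$-transitively on a non-discrete locally compact space. If the characteristic is different from $2$, then $G$ splits.
\end{theorem}
\begin{proof}
For a neighbourhood $Y$ of $0$ put $T_Y=\{i_ai:a\in Y\}$. Let $Z$ be the set of elements of $G$ which centralize some $T_Y$. This is a subgroup, and it is normalized by $H$, as $hT_Yh^{-1}=T_{hY}$. By Proposition \ref{abelian} it contains $T_B$. Since $H$ is transitive on $T\setminus\{1\}$, it contains $T$.

Every $g\in Z$ commutes with some translation $\tau\ne1$. If $g$ fixes a point $x$, it also fixes $\tau x\ne x$, and $g=1$. So $Z$ acts freely. As its subset $T$ already moves $0$ to every point, $Z=T$. We conclude by Fact \ref{basic}(4).
\end{proof}

We now write $U$ for the group $T$, and use additive notation.

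\begin{corollary}\label{structure}
The orbit map from $U$ to $X$ is a homeomorphism, and $P$ is a compact open pro-$p$ subgroup of $U$. In characteristic $0$ we have $U\cong\Q_p^n$ for some $n$, and $H$ is a $p$-adic Lie group.
\end{corollary}
\begin{proof}
The closure of $U$ is abelian and transitive, hence regular. So $U$ is closed and contains $P$, and the first assertion follows from Fact \ref{open} and Lemma \ref{orbits}.

In characteristic $0$ the group $U$ is torsion-free, so $pP$ is a non-trivial closed normal subgroup of $L$. By Lemma \ref{orbits} it has finite index in $P$, whence $P\cong\Z_p^n$. The transitivity of $H$ gives $pU=U$, and Lemma \ref{prime} gives $U=\bigcup_jp^{-j}P$. Thus $U\cong\Q_p^n$. Finally the compact open subgroup $V$ of $H$ embeds as a closed subgroup of $\GL_n(\Z_p)$.
\end{proof}

\section{Sharply $3$-transitive groups}
In this section $G$ is a $\sigma$-compact totally disconnected locally compact group, acting continuously and sharply $3$-transitively on a non-discrete locally compact space $X$, in characteristic $\ne2$. We do not assume that $X$ is compact.

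Fix three distinct points $\infty$, $0$ and $e$, and put $H=G_{\infty,0}$. The previous sections apply to $G_\infty$. So we may identify $X\setminus\{\infty\}$ with a locally compact abelian group $U$, and $G_\infty$ with $U\rtimes H$. The only involution of $H$ is $-1$. Since $a\mapsto i_a(0)=2a$ is bijective, $U$ is uniquely $2$-divisible.

For $a\in U\setminus\{0\}$ let $w_a$ be the element of $G$ which fixes $a$ and exchanges $0$ and $\infty$. It is an involution, and $hw_ah^{-1}=w_{ha}$ for $h\in H$. As $w_a$ normalizes $H$, it commutes with $-1$. So $w_{-a}=w_a$, and the fixed points of $w_a$ are $a$ and $-a$. We put
\[w=w_e,\qquad q_a=w_aw\in H,\qquad q_0=0,\]
and view the $q_a$ as endomorphisms of $U$. Note that $C_H(w)=\{\pm1\}$, since this group preserves $\{e,-e\}$.

\begin{lemma}\label{invert}
The involution $w$ inverts an open subgroup of $H$.
\end{lemma}
\begin{proof}
If $p=2$, the characteristic is $0$, and $H$ is a $2$-adic Lie group by Corollary \ref{structure}. As $C_H(w)$ is finite, $w$ acts as $-1$ on the Lie algebra, and inverts a neighbourhood of the identity.

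Suppose $p$ is odd, and choose $u\in P\setminus\{0\}$. The $V$-invariant open subgroups of $P$ form a basis of neighbourhoods of $0$. Fix one, $P_1$, with $u+P_1\subseteq Vu$. Then the stabilizer $V_1$ of $u+P_1$ in $V$ acts regularly on this coset. For a $V$-invariant open subgroup $P_2\le P_1$, the stabilizer of $u+P_2$ has index $|P_1:P_2|$ in $V_1$. These stabilizers form a basis of neighbourhoods of the identity, so $V_1$ is an open pro-$p$ subgroup of $H$.

Hence $A=V_1\cap wV_1w$ is a $w$-invariant open pro-$p$ subgroup with $C_A(w)=\{1\}$. For $g\in A$, let $r$ be the unique square root of $g^{-1}wgw$ in $A$. Then $w$ inverts $r$ and centralizes $gr$. So $g=r^{-1}$ is inverted by $w$.
\end{proof}

\begin{lemma}\label{commute}
The endomorphisms $q_a$ commute with one another.
\end{lemma}
\begin{proof}
Consider $g=q_a$ and $g'=q_b$ with $a,b\ne0$. The involutions $w_a$ and $w_b$ are $H$-conjugate to $w$. So by Lemma \ref{invert} there is an open subgroup $A\le H$ inverted by $w$, $w_a$ and $w_b$. It is abelian, and centralized by $g$ and $g'$.

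Let $R$ be the commutative ring of endomorphisms of $U$ generated by $A$. The subgroup $Re$ contains the open set $Ae$, so it is a neighbourhood of $0$. Choose $h\in A\setminus\{1\}$ so close to $1$ that $u=(h-1)e$ satisfies $gu=re$ and $g'u=r'e$ for some $r,r'\in R$. Then
\[(h-1)gg'u=g(h-1)r'e=gr'u=r'gu=r're,\]
and similarly $(h-1)g'gu=rr'e$. Now $h-1$ is injective, as $h$ fixes no non-zero element of $U$. So $gg'u=g'gu$ and $u\ne0$, whence $gg'=g'g$.
\end{proof}

The computation in the next proof is essentially the one by which De Medts and Weiss \cite{DW} recognize Moufang sets with abelian Hua subgroup.

\begin{theorem}\label{three}
Let $G$ be a $\sigma$-compact totally disconnected locally compact group acting continuously and sharply $3$-transitively on a non-discrete locally compact space $X$, in characteristic different from $2$. Then there are a non-archimedean local field $k$ and a homeomorphism of $X$ with $\PP^1(k)$ under which
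\[\PSL_2(k)\le G\le\PGaL_2(k).\]
\end{theorem}
\begin{proof}
For $b\in U$ let $j_b\in G_\infty$ be the map $x\mapsto b-x$. If $b\ne0$, then both $j_bw_bj_b$ and $wj_{w(b)}w$ fix $0$ and exchange $b$ and $\infty$, so they are equal. Evaluating at $c\in U\setminus\{0,b\}$ we get
\[b-w_b(b-c)=w\big(w(b)-w(c)\big).\]
The right-hand side changes sign when $b$ and $c$ are exchanged. Hence
\[w_b(b-c)=w_c(b-c)+b+c.\]
Put $c=a$ and $b=a+x$. Since $w_a=q_aw$ and $q_xw(x)=x$, this reads
\begin{equation}\label{hua}
(q_{a+x}-q_a-q_x)\,w(x)=2a
\end{equation}
whenever $a$, $x$ and $a+x$ are non-zero. It also holds for $a=0$ and for $a=-x$, so it holds for all $a\in U$ and $x\in U\setminus\{0\}$.

Let $k$ be the ring generated by the $q_a$, which is commutative by Lemma \ref{commute}. By (\ref{hua}), every non-zero element of $U$ generates $2U=U$ as a $k$-module. So $U$ is a faithful simple module, $k$ is a field, and we may identify $k$ with $U$ via $r\mapsto re$. Now (\ref{hua}) says that $q_{a+x}-q_a-q_x=2a/w(x)$. The left-hand side is symmetric, so $a\,w(a)=x\,w(x)$ for all $a,x\in k^\times$. As $w(1)=1$, we obtain $w(x)=1/x$ and $q_a=a^2$.

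For $h\in H$ and $a\ne0$ we have
\[hq_ah^{-1}=w_{ha}w_{he}=q_{ha}q_{he}^{-1}\in k.\]
So $H$ normalizes $k$ and acts semilinearly, and $G=\langle U,H,w\rangle\le\PGaL_2(k)$. On the other hand $G$ contains $\langle U,wUw\rangle=\PSL_2(k)$.

It remains to check the topology. Addition is continuous by Corollary \ref{structure}, and inversion is given by $w$. The map $a\mapsto q_a$ is continuous on $k^\times$, since $h\mapsto he$ is a homeomorphism from $H$ to $k^\times$ and $q_{he}=hwh^{-1}w$. Multiplication by a fixed element of $k$ is continuous, as that element is a difference of two squares. Near any given $a$, and for a suitable constant $c\ne0$, we have $a\pm c\ne0$ and
\[ax=(4c)^{-1}(q_{a+c}x-q_{a-c}x).\]
So multiplication is jointly continuous. Thus $k$ is a non-discrete totally disconnected locally compact field, that is, a non-archimedean local field. The neighbourhoods of $\infty$ are the images under $w$ of the neighbourhoods of $0$, so $X$ carries the usual topology of $\PP^1(k)$.
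\end{proof}

\begin{corollary}\label{list}
The groups in Theorem \ref{three} are the preimages in $\PGaL_2(k)$ of those subgroups of $(k^\times/k^{\times2})\rtimes\Aut(k)$ which act regularly on $k^\times/k^{\times2}$, where $k$ ranges over the non-archimedean local fields of characteristic $\ne2$. In particular $\PSL_2(k)$ has finite index $|k^\times:k^{\times2}|$ in $G$.
\end{corollary}
\begin{proof}
The group $\PSL_2(k)$ acts freely on the triples of distinct points of $\PP^1(k)$. Its orbits are indexed by the finite group $k^\times/k^{\times2}$, and they are permuted in the natural way by $\PGaL_2(k)/\PSL_2(k)\cong(k^\times/k^{\times2})\rtimes\Aut(k)$. An intermediate group is sharply $3$-transitive if and only if its image is regular on these orbits. It is then a finite extension of $\PSL_2(k)$ acting by homeomorphisms, since automorphisms of $k$ are continuous. Hence it is $\sigma$-compact, totally disconnected and locally compact.
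\end{proof}

\begin{remark}
One always has $G=\PGL_2(k)$ among these groups, and there is no other if $\Aut(k)$ is trivial, as for $k=\Q_p$. The others are analogues of Zassenhaus' finite groups $M(q^2)$.
\end{remark}

For half of the regular trees the hypothesis on the characteristic is automatic.

\begin{corollary}
Let $G$ be a closed group of automorphisms of a regular tree of finite even degree at least $4$. If $G$ is sharply $3$-transitive on the ends, then it is one of the groups of Corollary \ref{list}.
\end{corollary}
\begin{proof}
An involution which fixes an end fixes a ray. As the degree is even, every fixed vertex has an even number of fixed neighbours. So the fixed subtree has no leaves, and contains a second end. Thus the characteristic is not $2$, and Theorem \ref{three} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABW}
T. Alt\i nel, A. Berkman and F. O. Wagner,
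Sharply $2$-transitive groups of finite Morley rank.
Preprint (2018), version of 2 June 2026.

\bibitem{AA}
M. Amelio and S. Andr\'e,
Non-split sharply 2- and 3-transitive groups in $\operatorname{SL}_n(\Z)$.
arXiv:2604.07001.

\bibitem{AAT}
M. Amelio, S. Andr\'e and K. Tent,
Non-split sharply 2-transitive groups of odd positive characteristic.
\emph{Int.\ Math.\ Res.\ Not.} (2025), no.~19, rnaf294.

\bibitem{BN}
A. Borovik and A. Nesin,
\emph{Groups of finite Morley rank}.
Oxford Logic Guides 26, OUP, 1994.

\bibitem{CDM}
P.-E. Caprace and T. De Medts,
Trees, contraction groups, and Moufang sets.
\emph{Duke Math.\ J.} \textbf{162} (2013), 2413--2449.

\bibitem{CG}
P.-E. Caprace and M. Gr\"uninger,
Boundary Moufang trees with abelian root groups of characteristic $p$.
arXiv:1406.5940.

\bibitem{CD}
M. Carette and D. Dreesen,
Locally compact convergence groups and $n$-transitive actions.
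\emph{Math.\ Z.} \textbf{278} (2014), 795--827.

\bibitem{DW}
T. De Medts and R. M. Weiss,
Moufang sets and Jordan division algebras.
\emph{Math.\ Ann.} \textbf{335} (2006), 415--433.

\bibitem{DDMS}
J. D. Dixon, M. du Sautoy, A. Mann and D. Segal,
\emph{Analytic pro-$p$ groups}, 2nd ed.
CUP, 1999.

\bibitem{Fo}
G. B. Folland,
\emph{A course in abstract harmonic analysis}.
CRC Press, 1995.

\bibitem{Gl}
G. Glauberman,
Central elements in core-free groups.
\emph{J. Algebra} \textbf{4} (1966), 403--420.

\bibitem{Gr}
T. Grundh\"ofer,
Sharply transitive linear groups and nearfields over $p$-adic fields.
\emph{Forum Math.} \textbf{1} (1989), 81--101.

\bibitem{Gru}
M. Gr\"uninger,
Special Moufang sets of finite dimension.
arXiv:2409.07445.

\bibitem{HR}
E. Hewitt and K. A. Ross,
\emph{Abstract harmonic analysis I}.
Springer Verlag, 1963.

\bibitem{Ker}
W. Kerby,
\emph{On infinite sharply multiply transitive groups}.
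Vandenhoeck \& Ruprecht, 1974.

\bibitem{KW}
W. Kerby and H. Wefelscheid,
Bemerkungen \"uber Fastbereiche und scharf zweifach transitive Gruppen.
\emph{Abh.\ Math.\ Sem.\ Univ.\ Hamburg} \textbf{37} (1972), 20--29.

\bibitem{RST}
E. Rips, Y. Segev and K. Tent,
A sharply 2-transitive group without a non-trivial abelian normal subgroup.
\emph{J. Eur.\ Math.\ Soc.} \textbf{19} (2017), 2895--2910.

\bibitem{RT}
E. Rips and K. Tent,
Sharply 2-transitive groups of characteristic 0.
\emph{J. Reine Angew.\ Math.} \textbf{750} (2019), 227--238.

\bibitem{Te}
K. Tent,
Sharply 3-transitive groups.
\emph{Adv.\ Math.} \textbf{286} (2016), 722--728.

\bibitem{Ti1}
J. Tits,
G\'en\'eralisations des groupes projectifs bas\'ees sur leurs propri\'et\'es de transitivit\'e.
\emph{Acad.\ Roy.\ Belgique Cl.\ Sci.\ M\'em.} \textbf{27} (1952), no.~2.

\bibitem{Ti2}
J. Tits,
Sur les groupes doublement transitifs continus.
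\emph{Comment.\ Math.\ Helv.} \textbf{26} (1952), 203--224; correction, \textbf{30} (1956), 234--240.

\end{thebibliography}
\end{document}
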